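\documentclass[10pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,times}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\qd}{\hfill$\square$\medskip}
\newcommand{\pf}{\medskip\noindent\textit{Proof.} }
\newcommand{\pfof}[1]{\medskip\noindent\textit{Proof of #1.} }
\newcommand{\CC}{\mathbb C}
\newcommand{\Out}{\mathrm{Out}(\Gamma)}
\newcommand{\Aut}{\mathrm{Aut}(\Gamma)}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}_d(\CC)}
\newcommand{\mo}{/\!\!/}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{beme}{Remark}[section]

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large The Levi problem for moduli spaces of Anosov representations}

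\vskip1cm
\begin{quote}
\textsc{Abstract.} Let $A$ be the space of Anosov characters of a word hyperbolic group $\Gamma$ in a complex semisimple Lie group. We show that $A$ is a Stein space. If $\Gamma$ is a closed surface group, then the quotient of $A$ by any subgroup of the mapping class group is Stein as well. In particular, the moduli spaces of quasi-Fuchsian and of quasi-Hitchin representations are Stein.
\end{quote}
\vskip1cm

\noindent
Let $\Gamma$ be a non-elementary word hyperbolic group with word length $|\gamma|$ and stable length $|\gamma|_\infty=\lim|\gamma^n|/n$. Let $G$ be a connected complex semisimple Lie group, $\nu$ its Jordan projection and $\Theta$ a set of simple roots which meets every component of the Dynkin diagram. A homomorphism $\rho:\Gamma\to G$ is called $\Theta$-Anosov if for some $c>0$
$$\alpha(\nu(\rho(\gamma)))\ge c\,|\gamma|_\infty\qquad\mbox{for all }\gamma\in\Gamma,\ \alpha\in\Theta .$$
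By \cite{KP} this agrees with the definition in \cite{L1} and \cite{GW}. The condition involves only eigenvalues, and it defines an open subset $A_\Theta(\Gamma,G)$ of the character variety $X(\Gamma,G)=\Hom(\Gamma,G)\mo G$.

\medskip\noindent
By a surface group we mean the fundamental group of a closed orientable surface $S$ of genus $g\ge2$. In this case $\Out$ is the extended mapping class group, and it acts properly discontinuously on $A_\Theta(\Gamma,G)$. Quasi-Fuchsian space $QF$ is a component of the Anosov locus for $\mathrm{PSL}_2(\CC)$. Quasi-Hitchin space is the component which contains the Hitchin representations when $G=\mathrm{PSL}_d(\CC)$ and $\Theta$ consists of all simple roots. We answer affirmatively both parts of the

\medskip\noindent
\underline{Levi problem for Anosov representations:}
\begin{center}
Is $A_\Theta(\Gamma,G)$ a Stein space? For a surface group, is $A_\Theta(\Gamma,G)/\Out$ a Stein space?
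\end{center}

\noindent
In rank one the first question is classical. Teichm\"uller space $\mathcal T$ is a domain of holomorphy (\cite{BE}) and is hyperconvex (\cite{Kr}), and $QF=\mathcal T\times\overline{\mathcal T}$ by \cite{Be}. Schottky spaces and other deformation spaces of Kleinian groups are treated in \cite{He} and \cite{KM}. These results rest on quasiconformal uniformization, which is not available in higher rank. For the complex geometry attached to Anosov representations see \cite{DuS}.

\medskip\noindent
The second question does not follow from the first. For $g\geq3$ the moduli space of curves is a quotient of $\mathcal T$ which contains compact curves. Moreover, a mapping class group invariant meromorphic function is constant as soon as it is defined on an invariant domain containing both quasi-Fuchsian and non-discrete characters (\cite{SS}). On $QF$ the Liouville action is an invariant K\"ahler potential (\cite{TT}), but it is not proper modulo the group. The closest analogue known to us is the theorem of \cite{BHH} that quotients of the crown of a symmetric space by cocompact lattices are Stein. We have found no earlier answer to the first question in higher rank, and none to the second even for $\mathrm{PSL}_2(\CC)$.

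\medskip\noindent
We obtain somewhat more than is asked. Write $A=A_\Theta(\Gamma,G)$.
\begin{enumerate}
\item $A$ is a Stein space (Corollary \ref{stein}).
\item If $\Gamma$ is a surface group, then $A/H$ is a Stein space for every subgroup $H$ of $\Out$ (Theorem \ref{main}).
\item If $\Gamma$ is one-ended, then $A$ is hyperconvex (Proposition \ref{hyperconvex}).
\end{enumerate}
Thus the moduli space of curves and the moduli spaces of Hitchin representations have natural Stein complexifications. Statement ii. fails for free groups (Remark \ref{free}).

\medskip\noindent
The main step is the construction of an invariant strictly plurisubharmonic function on $A$ which is an exhaustion modulo $\Out$. To two disjoint arcs $B=(I,J)$ in the circle $\partial\Gamma$ one attaches a logarithmic cross ratio $m(B)$, which is a holomorphic function on $A$. If $B^\perp$ denotes the pair of complementary arcs, then
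$$\sup_B|m(B)\,m(B^\perp)|$$
turns out to be finite, invariant and plurisubharmonic. A bound on it says that $m(B)$ and $m(B^\perp)$ are never both large, and this is essentially Gromov's four point condition. In this way compactness modulo $\Out$ is reduced to a statement about actions on hyperbolic metric spaces.

\section{Stein spaces and character varieties}\label{prelim}

All complex spaces are reduced. An upper semicontinuous function is plurisubharmonic if its pull back to every holomorphic disc is subharmonic. By \cite{FN} it is then locally the restriction of a plurisubharmonic function of an ambient space. It is strictly plurisubharmonic if it is locally the sum of a plurisubharmonic function and the restriction of a smooth strictly plurisubharmonic one. A Stein space is hyperconvex if it carries a continuous plurisubharmonic function $u<0$ such that $\{u\le c\}$ is compact for all $c<0$.

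\begin{theo}\label{levi} \
\begin{enumerate}
\item A complex space with a continuous strictly plurisubharmonic exhaustion is Stein.
\item Let $Y$ be Stein. Then every unramified covering of $Y$, every space with a finite holomorphic map to $Y$ and every quotient of $Y$ by a finite group is Stein.
\end{enumerate}
\end{theo}

\pf For i. see \cite{N} and \cite{FN}, and for coverings see \cite{St}. The other statements are standard. \qd

\begin{beme}\label{git} We use three facts from invariant theory.
\begin{enumerate}
\item Every compact subset of $X(\Gamma,G)$ is the image of a compact subset of $\Hom(\Gamma,G)$ (see \cite{Sch}).
\item A holomorphic homomorphism $\tau:G\to\SL$ with finite kernel induces a finite map $\tau_*:X(\Gamma,G)\to X(\Gamma,\SL)$ (see \cite{V}).
\item Let $t_\gamma([\rho])=\tr\rho(\gamma)$. There is a finite set $F\subset\Gamma$ such that $(t_\gamma)_{\gamma\in F}$ is a closed embedding of $X(\Gamma,\SL)$ in $\CC^F$ (see \cite{P}).
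\end{enumerate}
\end{beme}

\noindent
Order the eigenvalues of a matrix so that $|\lambda_1|\ge\dots\ge|\lambda_d|$. Let $\tau:G\to\SL$ be an irreducible representation whose highest weight $\omega$ is a positive multiple of the sum of the fundamental weights belonging to $\Theta$. Its kernel is finite. Each $\omega-\alpha$ with $\alpha\in\Theta$ is a weight, and every weight other than $\omega$ lies below one of these. Hence
$$\log|\lambda_1/\lambda_2|(\tau(h))=\min_{\alpha\in\Theta}\alpha(\nu(h))\qquad\mbox{for }h\in G.$$
So $A_\Theta(\Gamma,G)$ is the preimage under $\tau_*$ of the Anosov locus of $\SL$ for the first simple root. The map $\tau_*$ is finite and $\Out$-equivariant. It therefore induces finite maps between the quotients by subgroups of $\Out$. By Theorem \ref{levi} it suffices to prove our results for $\SL$ and the first simple root.

\section{The geometry of the Anosov locus}\label{locus}

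From now on $X=X(\Gamma,\SL)$. For $\chi=[\rho]\in X$ put
$$a_\gamma(\chi)=\log|\lambda_1/\lambda_2|(\rho(\gamma)),\qquad
\ell_\gamma(\chi)=\log|\lambda_1/\lambda_d|(\rho(\gamma)),\qquad
\Lambda=\sum_{\gamma\in F}\ell_\gamma .$$
These functions are continuous on $X$, and $A$ is the set of all $\chi$ with $a_\gamma(\chi)\ge c|\gamma|_\infty$ for some $c>0$ and all $\gamma$. Since $|t_\gamma|\le de^{\ell_\gamma}$, the sets $\{\Lambda\le R\}$ are compact in $X$. For $\varphi\in\Aut$ we write $\chi\varphi=[\rho\circ\varphi]$. If $\gamma$ has infinite order, then $\gamma^+$ and $\gamma^-$ denote its attracting and repelling fixed points in $\partial\Gamma$.

\medskip\noindent
We recall the basic properties of Anosov representations (see \cite{GW} and \cite{BPS}).

\begin{theo}\label{anosov} The Anosov representations are open in $\Hom(\Gamma,\SL)$, and they have the following properties.
\begin{enumerate}
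\item On each compact set of Anosov representations there are $C,c>0$ such that the first two singular values satisfy $(\sigma_2/\sigma_1)(\rho(\gamma))\le Ce^{-c|\gamma|}$ for all $\gamma$.
\item There are $\rho$-equivariant maps $p:\partial\Gamma\to\mathbb P(\CC^d)$ and $\xi:\partial\Gamma\to\mathbb P((\CC^d)^*)$ such that $\xi_x(p_y)=0$ if and only if $x=y$. The line $p_{\gamma^+}$ is the $\lambda_1$-eigenline of $\rho(\gamma)$, and $\ker\xi_{\gamma^-}$ is the complementary invariant hyperplane.
\item The points $p_x$ and $\xi_x$ depend continuously on $(\rho,x)$. They are H\"older continuous in $x$, uniformly for $\rho$ in a compact set.
\end{enumerate}
\end{theo}

\noindent
The uniformity in i. is the stability of dominated splittings. It implies the uniformity in iii., because $p_x$ and $\xi_x$ are limits of singular directions along a geodesic ray to $x$ and consecutive terms differ by $O(\sigma_2/\sigma_1)$.

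\medskip\noindent
By Remark \ref{git} i. the set $A$ is open, and for every compact $K\subset A$ there are $c,C>0$ with
\begin{equation}\label{bilip}
c\,|\gamma|_\infty\le a_\gamma\le\ell_\gamma\le C\,|\gamma|_\infty\qquad\mbox{on }K\mbox{ for all }\gamma\in\Gamma .
\end{equation}
If $\chi$ and $\chi\varphi$ both lie in $K$, then $c|\varphi(\gamma)|_\infty\le C|\gamma|_\infty$ for all $\gamma$. For a surface group only finitely many mapping classes satisfy such a bound. This is the proper discontinuity mentioned above.

\medskip\noindent
Let $\gamma$ have infinite order. On $A$ the eigenvalues $\lambda_1$ and $\lambda_d$ of $\rho(\gamma)$ are simple roots of the characteristic polynomial, so they are holomorphic. Thus $\ell_\gamma$ and $\Lambda$ are pluriharmonic on $A$. The polynomial
$$Q_\gamma(T)=\det(T-\rho(\gamma))/(T-\lambda_1)$$
has holomorphic coefficients. The logarithm of the largest modulus of its roots is therefore plurisubharmonic, and so is $-a_\gamma$.

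\begin{prop}\label{boundary}
There is a continuous plurisubharmonic function $u<0$ on $A$ such that $\{\Lambda\le R,\ u\le-\varepsilon\}$ is a compact subset of $A$ for all $R,\varepsilon>0$.
\end{prop}

\pf The set $\{\Lambda\le j\}\setminus A$ is compact, and at each of its points $a_\gamma<|\gamma|_\infty/j^2$ for some $\gamma$. Hence there is a non-empty finite set $F_j$ of elements of infinite order such that
$$u_j=-j\min_{\gamma\in F_j}a_\gamma/|\gamma|_\infty$$
is larger than $-1/j$ on this set. Each $u_j$ is continuous on $X$, and it is negative and plurisubharmonic on $A$. By (\ref{bilip}) we have $u_j\to-\infty$ locally uniformly on $A$. So $u=\max_ju_j$ is locally a finite maximum. Finally, $u(\chi)\to0$ when $\chi$ tends to a point of $X\setminus A$. \qd

\noindent
The function $\sigma=\log(1+\sum_{\gamma\in F}|t_\gamma|^2)$ is a strictly plurisubharmonic exhaustion of $X$. Hence $\sigma-1/u$ is one of $A$, and we obtain

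\begin{corr}\label{stein} $A$ is a Stein space. \qd
\end{corr}

\section{The logarithmic cross ratio}\label{cross}

Choose vectors representing $p_x$ and $\xi_x$ and put $D(x,y)=\xi_x(p_y)\,\xi_y(p_x)$. If $\{x_1,x_2\}\cap\{x_3,x_4\}=\emptyset$, then
$$b(x_1,x_2,x_3,x_4)=\frac{D(x_1,x_3)\,D(x_2,x_4)}{D(x_1,x_4)\,D(x_2,x_3)}\in\CC^*$$
does not depend on the choices and is $\Gamma$-invariant. It is a symmetrized form of Labourie's cross ratio (\cite{L2}).

\begin{lemm}\label{holo}
The function $b$ depends on $\rho$ only through $\chi=[\rho]$. It is continuous in $(\chi,x_1,\dots,x_4)$ and holomorphic in $\chi\in A$.
\end{lemm}

\pf Let $\Pi(x,y)$ be the projection onto $p_y$ along $\ker\xi_x$. Then
$$b=\tr\big(\Pi(x_1,x_4)\Pi(x_2,x_3)\big)\cdot\tr\big(\Pi(x_4,x_1)\Pi(x_3,x_2)\big).$$
We have $\Pi(\gamma^-,\gamma^+)=Q_\gamma(\rho(\gamma))/Q_\gamma(\lambda_1)$. So if $(x_1,x_4)$ and $(x_2,x_3)$ are of the form $(\gamma^-,\gamma^+)$, then $b$ is a polynomial in traces with coefficients holomorphic on $A$. Such pairs are dense in $\partial\Gamma\times\partial\Gamma$ (\cite{Gr}). The lemma now follows from Theorem \ref{anosov} iii. and Remark \ref{git} i., since locally uniform limits of holomorphic functions are holomorphic. \qd

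\noindent
From here until Proposition \ref{hyperconvex} let $\Gamma$ be a surface group. We realize it as a Fuchsian group and identify $\partial\Gamma$ with the unit circle. A \emph{box} is a pair $B=(I,J)$ of disjoint closed arcs of positive length. We write $I=[x_1,x_2]$ and $J=[x_3,x_4]$ with $x_1,\dots,x_4$ in cyclic order, and put $B^\perp=([x_2,x_3],[x_4,x_1])$.

\medskip\noindent
Choose continuous representatives of $p$ and $\xi$ over $I$ and $J$, and a continuous logarithm $E$ of $D$ on $I\times J$. Define
$$m(B)=E(x_1,x_3)+E(x_2,x_4)-E(x_1,x_4)-E(x_2,x_3).$$
Equivalently, $m(B)$ is the value at $y=x_2$ of the continuous logarithm of $y\mapsto b(x_1,y,x_3,x_4)$ on $I$ which vanishes at $x_1$. Hence $m(B)=m(\chi,B)$ is continuous in $(\chi,B)$ and holomorphic in $\chi$. It is $\Gamma$-invariant, symmetric in $I$ and $J$, additive under subdivision of $I$ and independent of the orientation of the circle. For quasi-Fuchsian groups it is, up to a factor, the complex Liouville distribution studied in \cite{DS}.

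\medskip\noindent
The aim of this section is

\begin{theo}\label{psh}
The functions
$$\Phi_1=\sup_B|m(B)\,m(B^\perp)|\qquad\mbox{and}\qquad\Phi_2=\sup_B\max\{0,-\re m(B)\}$$
are finite, continuous, plurisubharmonic and $\Out$-invariant on $A$.
\end{theo}

\noindent
We compare $m$ with the Liouville measure
$$m_0(B)=\log\frac{|x_1-x_3|\,|x_2-x_4|}{|x_1-x_4|\,|x_2-x_3|}>0,$$
which is $\Gamma$-invariant and additive as well. Ptolemy's theorem gives
\begin{equation}\label{ptolemy}
e^{-m_0(B)}+e^{-m_0(B^\perp)}=1,\qquad
e^{m_0(B)}-1=\frac{|x_1-x_2|\,|x_3-x_4|}{|x_1-x_4|\,|x_2-x_3|}.
\end{equation}
The action of $\Gamma$ on distinct triples is cocompact. So there is $\eta>0$ such that every box has a translate for which $x_1,x_3,x_4$ have mutual distances at least $\eta$. We call such a box \emph{normalized}. For normalized boxes $e^{m_0(B)}-1$ is comparable to $|x_1-x_2|/|x_2-x_3|$. Hence those with $1/r\le m_0(B)\le r$ form a compact set. So do those with $m_0(B)\le1$, if we admit the limiting case $x_1=x_2$, in which $m=0$.

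\begin{lemm}\label{estimate}
For every compact $K\subset A$ there are $C,\theta>0$ such that on $K$
\begin{enumerate}
\item $|m(B)|\le C\,m_0(B)^\theta$ if $m_0(B)\le1$,
\item $|m(B)|\le C\,m_0(B)$ if $m_0(B)\ge1$,
\item $\re m(B)\ge0$ if $m_0(B)\ge C$.
\end{enumerate}
\end{lemm}

\pf Lift $K$ to a compact set of representations. We may assume that $B$ is normalized.

Let $m_0(B)\le1$. By compactness $m(B)$ is bounded, and the flags at $x_1,y,x_3,x_4$ with $y\in I$ stay in a compact subset of the open set on which $b$ is a smooth function of the flags. We have $|x_1-y|\le C_1m_0(B)$ and $b(x_1,x_1,x_3,x_4)=1$. So Theorem \ref{anosov} iii. gives
$$|b(x_1,y,x_3,x_4)-1|\le C_2\,m_0(B)^\theta\qquad\mbox{for all }y\in I.$$
When the right hand side is at most $1/2$, the number $m(B)$ is the principal logarithm of $b(x_1,\dots,x_4)$, and i. follows. Otherwise $m_0(B)$ is bounded from below, and i. follows from the boundedness of $m(B)$.

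For ii. cut $I$ into $\lceil m_0(B)\rceil$ arcs which define boxes with $m_0\le1$, and add up.

For iii. use unit representatives. If $m_0(B)\to\infty$, then $|x_2-x_3|\to0$. Hence $D(x_2,x_3)\to0$ uniformly on $K$, while $|D(x_1,x_3)|$ and $|D(x_2,x_4)|$ are bounded from below and $|D(x_1,x_4)|\le1$. So $\re m(B)=\log|b|\to\infty$ uniformly on $K$. \qd

\pfof{Theorem \ref{psh}} Let $s=\min\{m_0(B),m_0(B^\perp)\}$. By (\ref{ptolemy}) the larger of the two numbers is $-\log(1-e^{-s})$. For small $s$ Lemma \ref{estimate} gives
$$|m(B)\,m(B^\perp)|\le C's^\theta|\log s|\qquad\mbox{and}\qquad-\re m(B)\le C's^\theta$$
on $K$. Thus $\Phi_1$ and $\Phi_2$ are locally uniform limits, as $r\to\infty$, of the corresponding suprema over the normalized boxes with $1/r\le m_0\le r$. These are suprema of compact continuous families of plurisubharmonic functions, so they are continuous and plurisubharmonic.

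An automorphism $\varphi$ induces a homeomorphism $\partial\varphi$ of the circle, and the limit maps of $\rho\circ\varphi$ are $p\circ\partial\varphi$ and $\xi\circ\partial\varphi$. Hence $m(\chi\varphi,B)=m(\chi,\partial\varphi(B))$, which proves the invariance. \qd

\section{Shortening of surface group actions}\label{short}

A metric space $Z$ is called $\delta$-hyperbolic if for all $z_1,\dots,z_4\in Z$ the distances $d_{ij}=d(z_i,z_j)$ satisfy
$$d_{12}+d_{34}\le\max\{d_{13}+d_{24},\,d_{14}+d_{23}\}+\delta .$$
The following result is due to Barnard \cite{Ba}, who works with ultracomplete spaces. We include a proof of the version that we need.

\begin{theo}\label{barnard}
For all $\delta,\varepsilon>0$ there is a number $R$, depending only on $\Gamma,F,\delta$ and $\varepsilon$, with the following property. Let $\Gamma$ act isometrically on a geodesic $\delta$-hyperbolic space $Z$, and assume that $d(z,\gamma^nz)\ge n\varepsilon$ for all $z\in Z$, $\gamma\ne1$ and $n\ge1$. Then there are $z\in Z$ and $\varphi\in\Aut$ with $d(z,\varphi(\gamma)z)\le R$ for all $\gamma\in F$.
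\end{theo}

\noindent
A \emph{spine} is a finite graph $\Sigma\subset S$ whose complement is an open disc. We consider pairs $(\Sigma,f)$, where $f$ is an equivariant map from the preimage of $\Sigma$ in the universal covering $\tilde S$ to $Z$ which is rectifiable on the edges. The length of the pair is the sum of the lengths of the images of the edges modulo $\Gamma$. Fix a pair whose length is less than the infimum plus $1$. After pruning, erasing vertices of valence two and straightening, we may assume that all vertices have valence at least three and that edges are mapped to geodesics. Then $\Sigma$ has at most $6g-3$ edges.

\medskip\noindent
Up to homeomorphisms of $S$ there are only finitely many such spines, and a lift of a homeomorphism to $\tilde S$ induces an automorphism of $\Gamma$. In the preimage of each model spine, a fixed vertex $v$ is joined to the vertices $\gamma v$, $\gamma\in F$, by paths with a bounded number of edges. Therefore Theorem \ref{barnard} follows from

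\begin{prop}
The lengths of the images of the edges of $\Sigma$ are bounded in terms of $g,\delta$ and $\varepsilon$.
\end{prop}

\pf Cut $S$ along $\Sigma$ and lift the result to $\tilde S$. This gives a polygon $\Delta$ with $n\le12g-6$ sides, and $f$ maps its boundary to a geodesic polygon. Choose $\delta_1=\delta_1(g,\delta)$ such that in a geodesic polygon in $Z$ with at most $12g$ sides every point has distance less than $\delta_1$ from another side. A chord of $\Delta$ is called \emph{short} if it joins interior points of two sides whose images have distance less than $\delta_1$. We first note the following.

\medskip\noindent
$(*)$ \textit{Let $J$ be an open arc in an edge of $\Sigma$ whose two copies in $\partial\Delta$ lie on different sides of a short chord. Then the image of $J$ has length less than $\delta_1+1$.}

\medskip\noindent
Indeed, add the chord to $\Sigma$, map it to a geodesic and remove $J$. The chord cuts the complement into two discs, and the removal of $J$ joins them to one disc. So we obtain a spine again, and $(*)$ follows from the choice of $(\Sigma,f)$.

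\medskip\noindent
Put $\delta_2=2\delta_1+1$, choose an integer $k$ with $k\varepsilon\ge\delta_2$ and let $L=2(k\delta_2+\delta_1)+1$. Suppose that a side $e:[0,T]\to\partial\Delta$, parametrized such that $x=f\circ e$ has unit speed, has length $T>nL$. Let $e'=\gamma e$ be the side paired with $e$.

A chord from $e(t)$ to $e'(t)$ projects to a simple closed curve in $S$ which represents $\gamma$ and meets $\Sigma$ once. If this curve bounded a disc, then the part of $\Sigma$ in the disc would have only one vertex of valence one. It would thus contain a circuit, which would disconnect $S\setminus\Sigma$. Hence $\gamma\ne1$.

Among the $n$ points $e(L),e(2L),\dots,e(nL)$ there are two, say $e(t)$ and $e(t')$ with $t'-t\ge L$, which are joined by short chords to the same side $e''\ne e$.

\medskip\noindent
Assume first that $e''\ne e'$. Then $e'$ lies in one of the two arcs of $\partial\Delta$ between $e$ and $e''$. The chord from $e(t)$ separates $e((t,t'))$ from one of these arcs, and the chord from $e(t')$ separates it from the other. So $(*)$ gives $t'-t<\delta_1+1$, a contradiction.

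\medskip\noindent
Now let $e''=e'$, and let the chord from $e(t)$ end at $e'(s)$. Since $S$ is orientable, $\partial\Delta$ runs through $e$ and $e'$ in opposite directions. Therefore the two copies of the arc with parameters between $s$ and $t$ lie on different sides of the chord. By $(*)$ we have $|s-t|<\delta_1+1$, and so $d(x(t),\gamma x(t))<\delta_2$. The same holds for $t'$.

Let $r_0=(t+t')/2$, and consider the quadrilateral with vertices $x(t)$, $x(t')$, $\gamma^kx(t')$ and $\gamma^kx(t)$. Two of its sides have length less than $k\delta_2$. By the choice of $L$ the point $\gamma^kx(r_0)$ has distance more than $\delta_1$ from these two sides. Hence there is $r\in[t,t']$ with
$$d(\gamma^kx(r_0),x(r))<\delta_1,\qquad\mbox{and then}\qquad|r-r_0|>k\varepsilon-\delta_1\ge\delta_1+1 .$$
The part of $\Delta$ between disjoint chords from $e(r_0)$ to $e'(r_0)$ and from $e(r)$ to $e'(r)$ projects to an annulus in $S$. This annulus meets $\Sigma$ only in the arc with parameters between $r_0$ and $r$, and its core represents $\gamma$. A suitable power of the Dehn twist in the annulus replaces this arc by one which has a lift from $\gamma^ke(r_0)$ to $e(r)$. The result is a spine. Map the new arc to a geodesic and keep $f$ elsewhere. This lowers the length by more than $1$, a contradiction. Thus $T\le nL$. \qd

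\section{Compactness modulo the mapping class group}\label{compact}

Let
$$\Phi_3=\max_{\gamma\ne1}1/\ell_\gamma .$$
Only finitely many conjugacy classes have stable length below a given bound. So by (\ref{bilip}) this is locally a finite maximum, and $\Phi_3$ is continuous, plurisubharmonic and $\Out$-invariant on $A$. We prove the following analogue of Mumford's compactness criterion.

\begin{theo}\label{mumford}
For every $M\ge1$ there is $R$ such that each $\chi\in A$ with $\Phi_1(\chi),\Phi_2(\chi),\Phi_3(\chi)\le M$ satisfies $\Lambda(\chi\varphi)\le R$ for some $\varphi\in\Out$.
\end{theo}

\noindent
Fix such a $\chi=[\rho]$. We use unit representatives of $p_x$ and $\xi_x$ and put
$$k(x,y)=\log|D(x,y)|\in[-\infty,0].$$
This function is symmetric and continuous, and it equals $-\infty$ exactly on the diagonal. We abbreviate $k_{ij}=k(x_i,x_j)$.

\begin{lemm}\label{four}
For all $x_1,\dots,x_4\in\partial\Gamma$ we have $k_{12}+k_{34}\le\max\{k_{13}+k_{24},\,k_{14}+k_{23}\}+2M$.
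\end{lemm}

\pf If two of the points coincide, then the left hand side is $-\infty$ or equals one of the two sums on the right. Otherwise the points are the corners of a box $B$. Up to order and a common additive constant, the three sums are then $0$, $-\re m(B)$ and $-\re m(B^\perp)$. All three are at most $M$, because $\Phi_2(\chi)\le M$. At least two are at least $-M$, because $\Phi_1(\chi)\le M\le M^2$. \qd

\noindent
We turn $k$ into a metric space by the tight span construction (\cite{Dr}, \cite{Lg}; for boundaries of hyperbolic spaces see \cite{Bi}). Let $\mathcal B$ be the space of bounded real functions on $\partial\Gamma$ with the supremum norm. For $f\in\mathcal B$ put
$$f^*(x)=\sup_y\,(k(x,y)-f(y)).$$
Since $\sup_yk(x,y)$ is bounded, $f^*$ lies in $\mathcal B$. The map $f\mapsto f^*$ reverses order and is $1$-Lipschitz. Let $Z=\{f\in\mathcal B;\ f=f^*\}$.

\begin{lemm}\label{span}
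$Z$ is a non-empty geodesic $2M$-hyperbolic space.
\end{lemm}

\pf The set
$$W=\{f;\ f\ge f^*\}=\{f;\ f(x)+f(y)\ge k(x,y)\mbox{ for all }x,y\}$$
is convex and contains $0$. We have $f(x)+f^*(y)\ge k(x,y)$ and $f^*(x)+f(y)\ge k(x,y)$. So $q(f)=(f+f^*)/2$ defines a $1$-Lipschitz map from $W$ to itself. For $f\in W$ the sequence $f_n=q^n(f)$ decreases, the sequence $f_n^*$ increases, and
$$0\le f_{n+1}-f_{n+1}^*\le f_{n+1}-f_n^*=(f_n-f_n^*)/2 .$$
Hence $q^n$ converges to a $1$-Lipschitz retraction of $W$ onto $Z$. It maps the segment between two points of $Z$ to a geodesic.

For $f_1,f_2\in Z$ we have
$$\sup(f_1-f_2)=\sup_{x,y}\,(k(x,y)-f_1(y)-f_2(x)).$$
The right hand side is symmetric in $f_1$ and $f_2$, so it equals $\|f_1-f_2\|$. Now subtract $\sum f_i(x_i)$ from both sides in Lemma \ref{four} and take the supremum over $x_1,\dots,x_4$. This gives the four point condition for $f_1,\dots,f_4\in Z$. \qd

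\pfof{Theorem \ref{mumford}} The function
$$\beta_\gamma(x)=\log\|\rho(\gamma)p_x\|+\log\|\xi_x\circ\rho(\gamma)^{-1}\|$$
is a cocycle, and $k(\gamma x,\gamma y)=k(x,y)-\beta_\gamma(x)-\beta_\gamma(y)$. Hence
$$(\gamma f)(\gamma x)=f(x)-\beta_\gamma(x)$$
defines an isometric action of $\Gamma$ on $\mathcal B$ which commutes with $f\mapsto f^*$. It therefore stabilizes $Z$.

At $x=\gamma^+$ we have $\rho(\gamma)p_x=\lambda_1p_x$ and $\xi_x\circ\rho(\gamma)^{-1}=\lambda_d^{-1}\xi_x$. Thus $\beta_\gamma(\gamma^+)=\ell_\gamma(\chi)$, and
$$\|\gamma f-f\|\ge\ell_\gamma(\chi)\qquad\mbox{for all }f\in Z .$$
In particular $\|\gamma^nf-f\|\ge n/M$ for $\gamma\ne1$. Theorem \ref{barnard} with $\delta=2M$ and $\varepsilon=1/M$ gives $f\in Z$ and $\varphi\in\Aut$ such that
$$\Lambda(\chi\varphi)=\sum_{\gamma\in F}\ell_{\varphi(\gamma)}(\chi)\le\sum_{\gamma\in F}\|\varphi(\gamma)f-f\|$$
is bounded by a constant which does not depend on $\chi$. \qd

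\section{The Stein quotients of the Anosov locus}\label{quotient}

Two things remain to be done. We need strict plurisubharmonicity, and we must keep the characters $\chi\varphi$ of Theorem \ref{mumford} away from the boundary of $A$. Both are achieved by summing over $\Out$.

\begin{lemm}\label{count}
Let $K\subset A$ be compact. The number of $\varphi\in\Out$ with $\min_{\chi\in K}\Lambda(\chi\varphi)\le R$ is finite and grows at most exponentially in $R$.
\end{lemm}

\pf By (\ref{bilip}) such a $\varphi$ satisfies $|\varphi(\gamma)|_\infty\le R/c$ for $\gamma\in F$. This leaves exponentially many possibilities for the conjugacy classes of these elements. Fix $\chi_0\in A$. The classes determine the numbers $t_\gamma(\chi_0\varphi)$, $\gamma\in F$, and hence $\chi_0\varphi$. So they determine $\varphi$ up to the finite stabilizer of $\chi_0$. \qd

\begin{prop}\label{phi0}
There is a continuous $\Out$-invariant strictly plurisubharmonic function $\Phi_0\ge0$ on $A$ such that $\{\Lambda\le R,\ \Phi_0\le M\}$ is a compact subset of $A$ for all $R$ and $M$.
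\end{prop}

\pf The function $h=\exp(\sigma-3\Lambda)$ is strictly plurisubharmonic on $A$, and $h\le Ce^{-\Lambda}$. Let $\kappa(s)=\int_0^se^{-1/r}\,dr$. Since $\kappa',\kappa''>0$ for $s>0$, the function $\kappa\circ h$ is strictly plurisubharmonic. It is at most $C\exp(-e^\Lambda/C)$. By Lemma \ref{count} the series
$$h^\sharp(\chi)=\sum_{\varphi\in\Out}\kappa(h(\chi\varphi))$$
converges locally uniformly. Its sum is continuous, invariant and strictly plurisubharmonic.

Let $K_1\subset K_2\subset\cdots$ be compact sets whose interiors cover $A$. By Lemma \ref{count} the set $E_n=(K_n\cdot\Out)\cap\{\Lambda\le n\}$ is a compact subset of $A$. With $u$ as in Proposition \ref{boundary}, choose $c_n>0$ such that $c_nu\le-n$ on $E_n$, and put
$$w_n=\max\{0,\ n-\Lambda+c_nu\}.$$
This function is continuous and plurisubharmonic. It vanishes on $\{\Lambda\ge n\}$ and on $E_n$, hence on all of $K_n\cdot\Out$. In the sum
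$$w(\chi)=\sum_{n\ge1}\ \sum_{\varphi\in\Out}w_n(\chi\varphi)$$
only finitely many $n$ contribute on a given compact set, and for each of them only finitely many $\varphi$. So $w$ is continuous, invariant and plurisubharmonic.

Put $\Phi_0=h^\sharp+w$ and fix $n>R+M+1$. On $\{\Lambda\le R,\ \Phi_0\le M\}$ we have $w_n\le M$ and therefore $u\le-1/c_n$. This set is compact by Proposition \ref{boundary}. \qd

\begin{theo}\label{main}
Let $\Gamma$ be a surface group. Then $A_\Theta(\Gamma,G)/H$ is a Stein space for every subgroup $H$ of $\Out$.
\end{theo}

\pf By Section \ref{prelim} it suffices to consider $A$. The function
$$\Phi=\Phi_0+\Phi_1+\Phi_2+\Phi_3$$
is continuous, invariant and strictly plurisubharmonic, and each summand is non-negative. By Theorem \ref{mumford} every orbit in $\{\Phi\le M\}$ meets the compact set $\{\Lambda\le R,\ \Phi_0\le M\}$, where $R$ depends only on $M$.

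Let $H_0$ be a torsion free normal subgroup of finite index in $\Out$. It acts freely on $A$, and $\Phi$ induces a strictly plurisubharmonic exhaustion of $A/H_0$. By Theorem \ref{levi} the space $A/H_0$ is Stein. Hence so is its covering $A/(H\cap H_0)$, and so is the quotient $A/H$ of this covering by a finite group. \qd

\noindent
We close with some complements. In the first two, $A$ may be any of the spaces $A_\Theta(\Gamma,G)$.

\begin{corr}
Let $\Gamma$ be a surface group and $H$ a subgroup of $\Out$. Then the $H$-invariant holomorphic functions on $A$ separate the $H$-orbits, and $H^j(H,\mathcal O(A))=0$ for all $j>0$.
\end{corr}

\pf The first statement is part of Theorem \ref{main}. The group $H'=H\cap H_0$ acts freely, and $A$ and $A/H'$ are Stein. So the Cartan--Leray spectral sequence gives $H^j(H',\mathcal O(A))=H^j(A/H',\mathcal O)=0$. The restriction from $H$ to $H'$ is injective, since the index is finite and the coefficients form a complex vector space. \qd

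\begin{prop}\label{hyperconvex}
If $\Gamma$ is a one-ended word hyperbolic group, then $A$ is hyperconvex.
\end{prop}

\pf Hyperconvexity is inherited under finite maps, so we work with $\SL$ again. The boundary $\partial\Gamma$ is connected and locally connected (\cite{BM}, \cite{Sw}), hence locally path connected. Let $\gamma\in F$ have infinite order, and let $U$ be a component of $\partial\Gamma\setminus\{\gamma^+,\gamma^-\}$. The group $\langle\gamma\rangle$ acts freely, properly and cocompactly on this complement. If the sets $\gamma^jU$ were pairwise distinct, then $U$ would be homeomorphic to a component of the compact quotient. It would then be open and closed in $\partial\Gamma$, which is impossible. So there is a path in $U$ from a point $x$ to $\gamma^jx$ for some $j>0$.

By equivariance,
$$b(\gamma^+,\gamma^-,x,\gamma^jx)=(\lambda_1/\lambda_d)(\rho(\gamma))^{2j}.$$
Continue the logarithm of $y\mapsto b(\gamma^+,\gamma^-,x,y)$ along the path, starting with the value $0$. By Lemma \ref{holo} we obtain $L_\gamma\in\mathcal O(A)$ with $\re L_\gamma=2j\ell_\gamma>0$.

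Let $v$ be the maximum of $-1$, of $u$ and of the finitely many functions $-\re(1/L_\gamma)$. It is negative, continuous and plurisubharmonic. On $\{v\le-\varepsilon\}$ we have $|L_\gamma|\le1/\varepsilon$, so $\Lambda$ is bounded there. This set is compact by Proposition \ref{boundary}. \qd

\begin{beme}\label{free}
Theorem \ref{main} does not extend to all hyperbolic groups. Let $\Gamma$ be free of rank $g\ge3$ and let $G=\mathrm{PSL}_2(\CC)$. Then $A$ is Schottky space, and $A/\Out$ is the quotient of the Teichm\"uller space of genus $g$ by the handlebody group. If it were Stein, then a torsion free subgroup of finite index in the handlebody group would be the fundamental group of an aspherical Stein manifold of dimension $3g-3$. Its cohomological dimension would be at most $3g-3$, whereas it equals $4g-5$ by \cite{Hi}.
\end{beme}

\end{document}
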